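# Adjoints of ideals and finitely many valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in an F-finite regular domain of prime characteristic, finitely many divisorial valuations determine the adjoints of all powers of an ideal. This answers a question of Hübl and Swanson for these rings, in every dimension and for every prime. We deduce that log canonical thresholds are attained by divisors and are rational. On a variety, one normal birational model computes the multiplier ideals for all real exponents, so the jumping numbers are discrete and rational. The only desingularization used is that of surfaces.

In characteristic 0 the finiteness properties of adjoint and multiplier ideals are read off from a log resolution. Lipman's definition [11] needs no resolution, but it imposes infinitely many conditions. With real exponents it reads as follows.

**Definition 0.1:** *Let $R$ be a regular domain, $I$ a non-zero ideal and $\lambda\ge 0$ a real number. Then*
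$$\operatorname{adj}(I^\lambda)=\bigcap_v\{r\in R\mid v(r)+v(J_{R_v/R})+1>\lambda v(I)\}.$$
*Here $J_{R_v/R}$ is the Jacobian ideal, and $v$ runs over the normalized **divisorial** valuations of $R$, that is, the non-trivial valuations of its field of fractions whose ring $R_v$ is essentially of finite type over $R$.*

Hübl and Swanson [7] ask whether there are finitely many such valuations $v_1,\dots,v_m$ with
$$\operatorname{adj}(I^n)=\bigcap_{i=1}^m\{r\in R\mid v_i(r)\ge v_i(I^n)-v_i(J_{R_{v_i}/R})\}\quad\text{for all }n.$$
They show that the Rees valuations suffice for generalized monomial ideals and in dimension two, but not in general. The answer is also yes when $I$ has a log resolution, for instance in excellent rings of dimension three [5]. Resolution theorems in all dimensions have been announced [6], [15]; we make no use of them.

In Section 5 we prove that the answer is yes for every ideal in every F-finite regular domain of characteristic $p>0$. It follows that adjoints commute with localization, and that log canonical thresholds are attained by divisors, hence rational. In Section 6 we treat all real exponents at once on normal varieties. The mixed characteristic case is not addressed.

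The closest earlier work is that of Canton [4]. Starting from a formula of Cascini, Mustaţă and Schwede, he defines the log discrepancy of any real valuation by means of the Frobenius. Following Jonsson and Mustaţă [8], he proves by compactness that multiplier ideals defined by *all real* valuations are coherent, and that some real valuation computes the threshold. Compactness does not produce a divisorial valuation. Similarly, Zhu [16] expresses the threshold as an infimum over all jet schemes. Our main step, Theorem 4.1, shows that such infima are attained by divisors.

To prove it we adjoin one variable at a time and move a valuation along the edges given by MacLane's key polynomials [13]. The Frobenius bounds the cost of a move, through the degree estimate that Blickle, Mustaţă and Smith [2] use for test ideals. A dimension count makes the cost small when the key polynomial has large degree, and integrality then removes it altogether. Sections 1 to 3 prepare this argument.

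## 1. Log discrepancies

All rings have characteristic $p>0$ and all valuations are real-valued. We write $\Gamma_v$ for the value group of $v$, and give sets of valuations the topology of pointwise convergence. F-finite Noetherian rings are excellent [9].

Let $K$ be an F-finite field. Fix a non-zero $p^{-1}$-linear map $\phi:K\to K$, that is, an additive map with $\phi(f^pg)=f\phi(g)$. Every $p^{-1}$-linear map on $K$ has the form $\phi(g\,\cdot)$. The next definition is the formula of Cascini, Mustaţă and Schwede, see [4].

**Definition 1.1:** *The **log discrepancy** of a valuation $v$ on $K$ is*
$$A(v)=\sup\{v(h)/(p-1)\mid h\in K,\ \phi(h)=1\}\in\mathbb R\cup\{\infty\}.$$

The function $A$ is homogeneous and lower semicontinuous. Taking $h=f/\phi(f)^p$ shows that $A(v)\le a$ if and only if $p\,v(\phi(f))\ge v(f)-(p-1)a$ for all $f$. By iteration,
$$q\,v(\phi^e(f))\ge v(f)-(q-1)a,\qquad q=p^e.\tag{1}$$

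We call a ring $R$ with field of fractions $K$ a **chart** if it is regular and F-finite and $\phi$ generates its module of $p^{-1}$-linear maps. We use the following standard facts, see [3]. Localizations of charts are charts. An F-finite domain with field of fractions $K$ becomes a chart after inverting one element. An F-finite regular domain is locally a chart for a suitable $\phi$. Finally, if $f$ is a non-zero element of a chart $R$, then $\phi^e(gf)=1$ for some $e\ge1$ and $g\in R$. In particular, a chart has no non-zero proper $\phi$-stable ideals.

**Lemma 1.2:** *Let $R$ be a chart. A non-trivial valuation $v$ that is non-negative on $R$ has $A(v)>0$. A closed set of valuations is compact if $A$ is bounded above on it and each element of $R$ has values bounded below on it.*

*Proof:* If $\phi^e(gf)=1$, then $v(f)\le(q-1)A(v)-v(g)$ by (1). This gives the first claim. It also bounds $v(f)$ on the given set for each $f\in K^*$, so Tychonoff's theorem applies. ∎

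**Lemma 1.3:** *Let $S$ be an F-finite regular local ring with field of fractions $K$ and regular system of parameters $\pi_1,\dots,\pi_d$. There is $h\in K$ with $\phi(h)=1$ such that $A(v)=v(h)/(p-1)$ for every valuation $v$ that is monomial in the $\pi_i$.*

*Proof:* Let $c_1=1,c_2,\dots$ lift a basis of the residue field over its $p$th powers. The elements $b=c_l\pi^\alpha$ with $0\le\alpha_i<p$ form a basis of $S$ over $S^p$. For positive weights their initial forms are independent over the $p$th powers of the associated graded ring. Hence $v(\sum a_b^pb)=\min v(a_b^pb)$, and by continuity this also holds for non-negative weights.

Put $b_0=(\pi_1\cdots\pi_d)^{p-1}$ and $\phi_S(\sum a_b^pb)=a_{b_0}$. Then $\phi_S(f)=1$ implies $v(f)\le v(b_0)$. Write $\phi=\phi_S(g\,\cdot)$ and take $h=b_0/g$. ∎

In particular, if $v$ is divisorial, the supremum in Definition 1.1 is attained and $A(v)\in\frac1{p-1}\Gamma_v$. By duality the $p^{-1}$-linear maps of $S$ form the module $\omega_S^{1-p}$, and $\phi_S$ generates it [3]. Also $\omega_{R_v/R}=J_{R_v/R}^{-1}$ by [12]. So for a normalized divisorial valuation of a chart $R$, the case $d=1$ gives
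$$A(v)=1+v(J_{R_v/R}).$$

## 2. Order functions

Let $B$ be a $\phi$-stable ring with field of fractions $K$, not necessarily Noetherian. We assume that $B$ contains an F-finite field over which $K$ is finitely generated.

**Definition 2.1:** *An **order function** is a map $\mu:B\to\mathbb R\cup\{\infty\}$ with $\mu(0)=\infty$, $\mu(1)=0$, $\mu(f-g)\ge\min(\mu(f),\mu(g))$ and $\mu(fg)\ge\mu(f)+\mu(g)$. It has **level** $a$ if*
$$p\,\mu(\phi(f))\ge\mu(f)-(p-1)a\quad\text{for all }f\in B.$$

The Samuel function $\bar\mu(f)=\lim\mu(f^n)/n$ is an order function with $\bar\mu\ge\mu$. It is homogeneous: $\bar\mu(f^n)=n\bar\mu(f)$.

**Proposition 2.2:** *Let $\mu$ have level $a$, with $\bar\mu$ finite on $B\setminus0$. Let $\Sigma$ be the set of valuations $v$ on $K$ with $v\ge\mu$ on $B$ and $A(v)\le a$. Then $\Sigma\neq\emptyset$, and there are a non-zero $u\in B$ and a constant $C$ such that*
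$$\mu(uf)\ge\inf_{v\in\Sigma}v(f)-C\quad\text{for all }f\in B.$$
*If $B$ is a chart, we may take $u=1$, and $\bar\mu(f)=\min_{v\in\Sigma}v(f)$.*

*Proof:* Let $x\in B$ with $y=\phi(x)\ne0$. Put $q=p^e$ and $r=(q-1)/(p-1)$. From $\phi(x/y^p)=1$ we get $\phi^e((x/y^p)^r)=1$, so
$$y^2f=\phi^e(f^qx^ry^{2q-pr}),\qquad 2q-pr\ge0.$$
Apply the analogue of (1) for $\mu$, divide by $q$, and let $e\to\infty$:
$$\mu(y^2f)\ge\bar\mu(f)+\frac{\bar\mu(x)+(p-2)\bar\mu(y)}{p-1}-a.\tag{2}$$
As $\mu(y^2)\le2\bar\mu(y)$, the case $f=1$ says that $\bar\mu$ has level $a$.

We now adapt Berkovich's construction of multiplicative seminorms [1, Chapter 1]. If $\rho$ is a homogeneous order function of level $a$ and $\rho(h)<\infty$, set
$$\rho_h(f)=\lim_n\big(\rho(fh^n)-n\rho(h)\big).$$
The sequence is non-decreasing, and $\rho_h\ge\rho$ is a homogeneous order function. It has level $a$ because $\phi(f)h^n=\phi(fh^{pn})$.

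Fix a non-zero $g\in B$. Consider the homogeneous $\rho\ge\bar\mu$ of level $a$ with $\rho(gf)=\bar\mu(g)+\rho(f)$ for all $f$. This set contains $\bar\mu_g$, and it is closed under suprema of chains and under $\rho\mapsto\rho_h$. A maximal element $\rho$ equals all its $\rho_h$, so it satisfies $\rho(fh)=\rho(f)+\rho(h)$. Moreover $\rho(g)=\bar\mu(g)$, and $\rho^{-1}(\infty)$ is a $\phi$-stable prime ideal not containing $g$.

Choose a finitely generated subalgebra $B'\subseteq B$ and $f_0\in B'$ such that $B'[1/f_0]$ is a chart. Every non-zero $\phi$-stable prime of $B$ contains $f_0$, as otherwise it would induce a non-zero proper $\phi$-stable ideal of this chart. So for $g=f_0f$ the function $\rho$ is a valuation $v\in\Sigma$, and
$$\bar\mu(f_0f)=v(f_0f)\ge\mu(f_0)+v(f).$$
By (2) we may take $u=y^2f_0$. If $B$ is a chart, take $y=f_0=1$. ∎

The next lemma is the dimension count. It will be applied to the field of fractions $G$ of an associated graded ring, in place of $K$.

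**Lemma 2.3:** *Let $G_0\subset\dots\subset G_d\subseteq G$ be F-finite fields, with $G$ finite over $G_d$. Suppose that $G_i=H_i(\xi_i)$, with $H_i$ finite over $G_{i-1}$ and $\xi_i$ transcendental over $H_i$. Put $m=[H_1:G_0]$. Let $B$ be a $\phi$-stable $G_0$-algebra with field of fractions $G$ such that $H_i[\xi_i]\subseteq G_{i-1}B$ for all $i$. Let $\mu$ be an order function on $B$ of level $a\ge0$ that is non-positive on $B\setminus0$ and zero on $G_0^*$. Assume, for constants $V,N,L\ge1$:*

(a) *$\dim_{G_0}\{f\mid\mu(f)\ge-M\}\le VM^d$ for all $M\ge1$.*

(b) *For $i\ge2$, every valuation $\nu\ge\mu$ that is trivial on $G_{i-1}$ satisfies $-\nu(\xi_i)\le N(A(\nu)+L)$.*

*Then $-\bar\mu(\xi_1)\ge\gamma m^{1/d}$, where $\gamma>0$ depends only on $a,d,V,N,L$.*

*Proof:* Fix $D_1>-\bar\mu(\xi_1)$. Define $a_0=a$, $a_i=a_{i-1}+D_i$, and $D_i=N(a_{i-1}+L)$ for $i\ge2$. Starting from $\mu_0=\mu$, we construct non-positive order functions $\mu_i\ge\mu$ of level $a_i$ on $G_iB$ that vanish on $G_i^*$.

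Apply Proposition 2.2 to $\mu_{i-1}$ and put $\rho=\inf_{\nu\in\Sigma}\nu$ on $G_{i-1}B$. Then $\rho\ge\mu_{i-1}$ has level $a_{i-1}$ and vanishes on $H_i^*$. It is non-positive, because $0\ge\mu_{i-1}(uf^n)\ge n\rho(f)-C$. By (b), or by the choice of $D_1$, we have $\rho(\xi_i)\ge-D_i$. Set
$$\mu_i(f)=\sup\Big\{\min_l\rho(f_l)\ \Big|\ f=\sum g_lf_l,\ g_l\in G_i,\ f_l\in G_{i-1}B\Big\}.$$
Each $g_l$ is a sum of terms $c^ph\xi_i^\alpha$ with $c\in G_i$, $h\in H_i$ and $0\le\alpha<p$, and
$$p\,\rho(\phi(h\xi_i^\alpha f_l))\ge\rho(f_l)-(p-1)(a_{i-1}+D_i).$$
Thus $G_iB$ is $\phi$-stable and $\mu_i$ has level $a_i$.

Let $\delta_i(M)=\dim_{G_i}\{\mu_i\ge-M\}$. There are $\delta_i(M)$ elements of $G_{i-1}B$ with $\rho\ge-M-1$ that are independent over $G_i$. Multiply them by the elements $uh\xi_i^l$, where $h$ runs over a basis of $H_i$ over $G_{i-1}$ and $0\le l\le M/D_i$. For large $M$ this gives
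$$\delta_{i-1}(3M)\ge[H_i:G_{i-1}]\,\frac M{D_i}\,\delta_i(M).$$
As $\delta_d\ge1$, condition (a) yields $m\le3^{d^2}VD_1\cdots D_d\le C'D_1(1+D_1)^{d-1}$, with $C'$ depending only on $a,d,V,N,L$. Since $m\ge1$, the lemma follows. ∎

## 3. Moving valuations

In this section and the next, $K$ is finitely generated over an F-finite field $k$, and valuations are trivial on $k$. A function of valuations is **piecewise linear** if it is built from finitely many functions $v\mapsto v(f)$, $f\in K^*$, by taking maxima and rational linear combinations. Let $\psi$ be piecewise linear and put $\Phi=A+\psi$.

Fix a transcendence basis $t,y_1,\dots,y_n$ of $K$ over $k$, and put
$$K_j=k(t,y_1,\dots,y_j),\qquad\mathcal V=\{v\mid v(t)=1\}.$$
Choose a chart $R=k[x_1^{\pm1},\dots,x_r^{\pm1}]$ such that the $x_l$ include $t$, the $y_j$, the elements occurring in $\psi$, and some $h$ with $\phi(h)=1$. Write $\|v\|=\max_l|v(x_l)|$. There is $L\ge1$ with $|\psi(v)-\psi(w)|\le L\|v-w\|$.

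We call $\Phi$ **proper** if its sublevel sets in $\mathcal V$ are compact. By Lemma 1.2 this holds if $\Phi(v)\to\infty$ as $\|v\|\to\infty$. Assume that $\Phi$ is proper. For a valuation $z$ on $K_j$ with $z(t)=1$, put
$$\Phi_j(z)=\min\{\Phi(w)\mid w\in\mathcal V\text{ extends }z\}.$$
Then $\Phi_j$ also has compact sublevel sets, and so is lower semicontinuous. It is finite at divisorial valuations.

Fix $j\ge1$. Put $F=K_{j-1}$, $y=y_j$ and $d=n-j+1$, and let $z$ be a divisorial valuation on $F$ with $z(t)=1$. We write $\operatorname{gr}$ and $\operatorname{in}$ for associated graded objects and initial forms. The **Gauss extension** of $z$ to $F(g)$ with value $s$ is $\sum a_ig^i\mapsto\min(z(a_i)+is)$.

We recall MacLane's description [13] of a divisorial extension $z'$ of $z$ to $F(y)$. It is obtained by finitely many augmentations along key polynomials of increasing degrees. Let $Q\in F[y]$ be the last of these, of degree $m$, and let $\Gamma$ be the group of values of the non-zero polynomials of degree less than $m$. There is $s_0\in\Gamma\cup\{-\infty\}$ such that
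$$z_s\Big(\sum a_iQ^i\Big)=\min_i\,(z'(a_i)+is),\qquad\deg a_i<m,$$
is a valuation for every real $s\ge s_0$, and $z'=z_s$ for some rational $s>s_0$. We call $(z_s)_{s>s_0}$ an **edge of degree $m$** over $z$. If $m=1$ then $s_0=-\infty$. Otherwise $z_{s_0}$ is divisorial and lies on an edge of smaller degree.

For rational $s>s_0$ the valuation $z_s$ is divisorial with value group $\Gamma+\mathbb Zs$. Its graded ring $\operatorname{gr}F[y]$ is a polynomial ring in $\operatorname{in}Q$ over a graded field of degree $m$ over $\operatorname{gr}F$. In particular $[\Gamma:\Gamma_z]\le m$. Since $[F(y):F(Q)]=m$, the fundamental inequality shows that *$z_s$ is the only extension to $F(y)$ of the Gauss extension on $F(Q)$ with value $s$.*

We use two filtered charts. The first is $B=FR$, where $B_M$ is the $F$-span of the products of at most $M$ of the $x_l^{\pm1}$. Write $\deg$ for the associated degree. There are constants $c,V$, independent of $z$, with
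$$p\deg\phi(f)\le\deg f+(p-1)c,\qquad\dim_FB_M\le VM^d\quad(M\ge1).\tag{3}$$
For the first inequality, write $f$ as a sum of terms $a^px^{p\beta}bx^\alpha$. Here $a\in F$, $p\sum|\beta_l|\le\deg f$, $|\alpha_l|<p$, and $b$ belongs to a fixed basis of $F$ over $F^p$. Only finitely many elements $\phi(bx^\alpha)$ occur.

The second chart is $B=FR[1/Q]$, with $1/Q$ as a further generator of degree one. Here (3) holds with $c+m+1$ and $(m+1)^dV$ in place of $c$ and $V$. Indeed $Q^MB_M\subseteq(FR)_{(m+1)M}$, and $\phi(Q^{-i}f)=Q^{-i'}\phi(Q^{pi'-i}f)$ for $i'=\lceil i/p\rceil$.

Let $B$ be either chart, with its constant $c$. Let $w\in\mathcal V$ extend $z$, with $A(w)<\infty$. For $\epsilon\ge0$ put
$$w_\epsilon(f)=\sup\Big\{\min_l\,(w(f_l)-\epsilon\deg f_l)\ \Big|\ f=\sum f_l,\ f_l\in B\Big\}.$$
This is an order function with $w-\epsilon\deg\le w_\epsilon\le w$. By (3) it has level $A(w)+c\epsilon$. Moreover, with initial forms taken for $w$,
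$$\operatorname{in}f\notin\operatorname{gr}B_M\quad\Longrightarrow\quad w_\epsilon(f)\le w(f)-\epsilon M,\tag{4}$$
because every decomposition of such an $f$ has a term of degree greater than $M$ and value at most $w(f)$.

**Lemma 3.1:** *Let $g\in B$ satisfy $\bar w_\epsilon(g)<w(g)$. For every $s\in[\bar w_\epsilon(g),w(g)]$ there is $w'\in\mathcal V$ that restricts on $F(g)$ to the Gauss extension of $z$ with value $s$, and satisfies*
$$\Phi(w')\le\Phi(w)+(c+L)\epsilon.$$

*Proof:* In the definition of $w_\epsilon(f)$ we may combine all terms of degree greater than $\deg f$ into one term of degree at most $\deg f$. Hence $\eta\mapsto\bar w_\eta(g)$ is Lipschitz with constant $\deg g$. So $s=\bar w_\eta(g)$ for some $\eta\le\epsilon$.

Proposition 2.2 gives a valuation $w'\ge w_\eta$ with $w'(g)=s$ and $A(w')\le A(w)+c\eta$. It extends $z$, and $\|w'-w\|\le\eta$. This gives the bound on $\Phi(w')$. If $s$ is irrational, $w'$ is necessarily a Gauss extension on $F(g)$. The remaining $s$ follow by taking limits in a compact sublevel set of $\Phi$. ∎

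**Lemma 3.2:** *$\Phi_{j-1}(z)$ is the infimum of $\Phi_j(z')$ over the divisorial extensions $z'$ of $z$ to $F(y)$.*

*Proof:* Choose $w$ over $z$ with $\Phi(w)=\Phi_{j-1}(z)$. We claim that $\operatorname{gr}F[y]$ has infinite rank over $\operatorname{gr}F$. Otherwise $F(y)$ has finite ramification index and residue degree over the discretely valued field $F$, so in the completion $\hat K$ the element $y$ is algebraic over $\hat F$. Then $K'=\hat FK$ has transcendence degree less than $d$ over $\hat F$, whence
$$[K':K'^p]<p^d[F:F^p]=[K:K^p].$$
But $A(w)<\infty$, so all $p^{-1}$-linear maps on $K$ are continuous and extend to $\hat K$. Therefore a basis of $K$ over $K^p$ stays independent over $\hat K^p$, a contradiction.

Take $B=FR$ and $\epsilon>0$. By the claim and (4), $w-w_\epsilon$ is unbounded on $F[y]\setminus0$. By Proposition 2.2, $\bar w_\epsilon-w_\epsilon$ is bounded. So $\bar w_\epsilon(g)<w(g)$ for some $g\in F[y]$. Apply Lemma 3.1 with $s$ rational. The restriction of $w'$ to $F(y)$ is divisorial, since $F(y)$ is finite over $F(g)$. Now let $\epsilon\to0$. ∎

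**Lemma 3.3:** *Let $s_0\in\mathbb Z\cup\{-\infty\}$. Let $f$ be a function on the rationals greater than $s_0$ that is Lipschitz with constant $C\ge1$ and satisfies $f(a/b)\in\frac1{Nb}\mathbb Z$. Then $f$ is piecewise linear with slopes in $\frac1N\mathbb Z$, and its breaks have denominators at most $2CN$.*

*Proof:* Let $a/b<a'/b'<a''/b''$ be consecutive terms of a Farey sequence, with values $f,f',f''$. The slopes on the two intervals are $bb'(f'-f)$ and $b'b''(f''-f')$, and they lie in $\frac1N\mathbb Z$. Since $b+b''=lb'$ for an integer $l$, their difference is
$$b'(b''f''+bf-lb'f')\in\tfrac{b'}N\mathbb Z.$$
Its absolute value is at most $2C$, so it vanishes if $b'>2CN$. Let the order of the Farey sequence tend to infinity. ∎

## 4. Divisorial minimizers

**Theorem 4.1:** *Let $K$ be finitely generated over an F-finite field $k$, let $\psi$ be piecewise linear, and let $\Phi=A+\psi$. For every $t\in K$ and every valuation $v$ with $v(t)=1$ there is a divisorial valuation $w$ with $w(t)=1$ and $\Phi(w)\le\Phi(v)$.*

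We prove this together with the following uniform statement, in the notation of Section 3.

**Proposition 4.2:** *Let $\Phi$ be proper and $1\le j\le n$. There are positive integers $N$ and $m_0$ such that the following hold for every divisorial $z$ on $K_{j-1}$ with $z(t)=1$.*

(i) *$\Phi_j(z')\in\frac1N\Gamma_{z'}$ for every divisorial extension $z'$ of $z$ to $K_j$.*

(ii) *On an edge of degree $m$ over $z$, the function $s\mapsto\Phi_j(z_s)$ of rational $s>s_0$ is Lipschitz and piecewise linear, with slopes in $\frac1N\mathbb Z$. It is non-decreasing if $m>m_0$. If $m\le m_0$, then $[\Gamma_{z_s}:\Gamma_z]\le N$ at every break.*

(iii) *The value $\Phi_{j-1}(z)$ is attained by $\Phi_j$ at a break with negative left slope on an edge of degree at most $m_0$.*

*Proof of Theorem 4.1 and Proposition 4.2:* The proposition implies the theorem for the same extension $K/k$. Indeed, choose an integer $b\ge\|v\|$ and add $M\max(0,\|w\|-b\,w(t))$ to $\psi(w)$. This does not change $\Phi(v)$ or decrease $\Phi$, and for large $M$ it makes $\Phi$ proper. Starting from the $t$-adic valuation on $K_0$, apply (iii) for $j=1,\dots,n$. All extensions to $K$ of the resulting valuation on $K_n$ are divisorial, and one of them minimizes $\Phi$.

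By induction we may therefore assume the theorem in smaller transcendence degree, over every F-finite field. We prove the proposition by descending induction on $j$.

*Step 1: Extending a valuation.* Let $z^{(j)}$ be divisorial on $K_j$, with $z^{(j)}(t)=1$. Use (iii) at the levels $i>j$ to choose successive extensions $z^{(i)}$, with key polynomials $Q_i$. Then choose $w$ over $z^{(n)}$ minimizing $\Phi$. The valuation $w$ is divisorial, and $\Phi(w)=\Phi_i(z^{(i)})$ for all $i\ge j$.

The index $[\Gamma_w:\Gamma_{z^{(j)}}]$ is bounded independently of $z^{(j)}$, and a fixed integer multiple of $\Phi(w)$ lies in $\Gamma_w$. This proves (i). We enlarge $N$ so that the left slopes at the $z^{(i)}$, $i>j$, are at most $-1/N$.

*Step 2: Valuations on the graded ring.* Let $G$ and $G^{(i)}$ be the fields of fractions of $\operatorname{gr}K$ and $\operatorname{gr}K_i$ for $w$. The map $\phi$ induces a $p^{-1}$-linear map $\bar\phi$ on $\operatorname{gr}K$, sending degree $\alpha$ to degree $(\alpha-(p-1)A(w))/p$. It is non-zero because the supremum defining $A(w)$ is attained. Extend it to $G$, and let $\bar A$ be its log discrepancy.

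We claim that if $i>j$, and $\nu$ is a valuation on $G$ that is trivial on $G^{(i-1)}$ and has $|\nu(\operatorname{in}x_l)|\le1$ for all $l$, then
$$-\nu(\operatorname{in}Q_i)\le N(\bar A(\nu)+L).\tag{5}$$

Let $E$ and $\kappa$ be the residue fields of $w$ and $z^{(i-1)}$. A valuation $\nu$ of $E$ over $\kappa$ extends uniquely to a homomorphism on the non-zero homogeneous elements of $\operatorname{gr}K$ with $\nu(\operatorname{in}t)=0$. Write $\nu[f]=\nu(\operatorname{in}f)$, and put
$$A'(\nu)=\sup\{\nu(\eta)/(p-1)\mid\eta\text{ homogeneous},\ \bar\phi(\eta)=1\}.$$
If $\eta_0$ is one such $\eta$, then $A'(\nu)-\nu(\eta_0)/(p-1)$ is the log discrepancy on $E$ for the map $\bar\phi(\eta_0\,\cdot)$. If (5) fails, restriction to $E$ gives a valuation with
$$A'(\nu)+L\max_l|\nu[x_l]|+\nu[Q_i]/N<0.\tag{6}$$
It is non-trivial. By Theorem 4.1 for $E$ over $\kappa$, some normalized divisorial $\nu$ satisfies (6).

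Choose elements $b_1,b_2,\ldots\in K_{i-1}$ lifting a transcendence basis of $\kappa$ over $k$. Choose an affine model of $K$ containing them, on which $w$ and the composite of $w$ with $\nu$ have centers of heights one and two. By desingularization in dimension two [10], the local ring at the second center is dominated by a two-dimensional regular local ring $S\subset K$, essentially of finite type over $k$, with parameters $\pi_1,\pi_2$, such that $S_{(\pi_1)}$ and $S/(\pi_1)$ are the valuation rings of $w$ and $\nu$.

Let $w^\epsilon$ be the monomial valuation with weights $w(\pi_1)+\epsilon\nu[\pi_1]$ and $\epsilon\nu[\pi_2]$. Every non-zero element of $S$ is a finite sum of distinct monomials times units [7, Proposition 1.3]. So for each $f\in K^*$,
$$w^\epsilon(f)=w(f)+\epsilon\nu[f]\quad\text{for all small }\epsilon\ge0.$$
For small $\epsilon$ the valuation $w^\epsilon$ is trivial on $k(b_1,b_2,\dots)$ and has $w^\epsilon(t)=1$. Only finitely many valuations of $K_{i-1}$ have these two properties. As $\nu[f]=0$ for $f\in K_{i-1}^*$, it follows that $w^\epsilon$ extends $z^{(i-1)}$ for small $\epsilon$.

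Take $h$ as in Lemma 1.3. Then $\bar\phi(\operatorname{in}h)=1$, so $A(w^\epsilon)\le A(w)+\epsilon A'(\nu)$. By (6),
$$\Phi(w^\epsilon)<\Phi(w)-\epsilon\nu[Q_i]/N\quad\text{for small }\epsilon>0.$$
Since $w$ minimizes $\Phi$ over $z^{(i-1)}$, we get $\nu[Q_i]<0$. On $K_{i-1}(Q_i)$ the valuation $w^\epsilon$ is a Gauss extension for irrational $\epsilon$, and by continuity for all small $\epsilon$. So it lies over the point with parameter $w(Q_i)+\epsilon\nu[Q_i]$ on the edge of $z^{(i)}$. For rational $\epsilon$ this contradicts the bound $-1/N$ on the left slope. This proves (5).

*Step 3: The Lipschitz estimate.* Let $z^{(j)}=z_s$ be a rational point of an edge of degree $m$, with key polynomial $Q$. Take either $g=Q$ and $B=FR$, or $g=1/Q$ and $B=FR[1/Q]$. On the ring $G^{(j-1)}\operatorname{gr}B$ put
$$\mu(\eta)=-\min\{M\ge0\mid\eta\in G^{(j-1)}\operatorname{gr}B_M\}.$$
By (3), $\mu$ has level $c$ for $\bar\phi$. Apply Lemma 2.3 to the tower $G^{(j-1)}\subset\dots\subset G^{(n)}$ and the elements $\operatorname{in}g,\operatorname{in}Q_{j+1},\dots,\operatorname{in}Q_n$. Condition (a) follows from (3), since elements with independent initial forms are independent. Condition (b) is (5).

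We obtain $\bar\mu(\operatorname{in}g)\le-\gamma m^{1/d}$. Applying (4) to the powers of $g$ gives
$$\bar w_\epsilon(g)\le w(g)-\epsilon\gamma m^{1/d}\quad\text{for all }\epsilon>0.$$
By Lemma 3.1 and the uniqueness property of edges, for rational $\tau>0$,
$$\begin{aligned}\Phi_j(z_{s-\tau})&\le\Phi_j(z_s)+Cm^{-1/d}\tau\qquad(s-\tau>s_0),\\ \Phi_j(z_{s+\tau})&\le\Phi_j(z_s)+C_m\tau.\end{aligned}\tag{7}$$
Here $C$ is independent of $z$, the edge and $s$, and $C_m$ depends on them only through $m$.

*Step 4: Conclusion.* Rescale both $s$ and $\Phi_j$ so that $\Gamma=\mathbb Z$. By (i) and (7), Lemma 3.3 applies. The slopes lie in $\frac1N\mathbb Z$ and are at least $-Cm^{-1/d}$, so they are non-negative for $m>m_0=\lceil(CN)^d\rceil$. For $m\le m_0$ the breaks have bounded denominators and $[\Gamma:\Gamma_z]\le m_0$. Replacing $N$ by a multiple gives (ii).

Call the breaks described in (iii) special. We show that for every divisorial $z'$ over $z$ there is a special point at which $\Phi_j\le\Phi_j(z')$, by induction on the degree of the edge of $z'$.

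Suppose that $\Phi_j(z_s)\le\Phi_j(z')$ along a sequence of rationals $s\to s_0$. Then $s_0\ne-\infty$ by properness, and $\Phi_j(z_{s_0})\le\Phi_j(z')$ by semicontinuity, so induction applies. Otherwise, since $\Phi_j(z_s)\to\infty$ as $s\to\infty$, the function in (ii) has a smallest minimizer. This is a break with negative left slope. So $m\le m_0$, and the point is special.

By (i) and (ii), the values of $\Phi_j$ at special points lie in a discrete group. They are bounded below, so one of them is least. By Lemma 3.2 it equals $\Phi_{j-1}(z)$. ∎

**Corollary 4.3:** *Let $g\in K^*$ and $\lambda\in\mathbb R$. If $A(v)+\psi(v)\le\lambda v(g)$ for some non-trivial valuation $v$, then the same holds for some divisorial valuation.*

*Proof:* If $v(g)\ne0$, rescale $v$ and apply Theorem 4.1 with $t=g^{\pm1}$. If $v(g)=0$, add $M|w(g)|$ to $\psi(w)$, with $M\ge|\lambda|$ an integer. Then rescale and use any $t$ with $v(t)>0$. ∎

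## 5. Adjoints and finitely many valuations

Let $B$ be a domain with field of fractions $K$, finitely generated either over an F-finite field or over a chart. Let $\Phi(v)=A(v)+\psi(v)-\lambda v(g)$, with $\psi$ piecewise linear, $\lambda$ real and $g\in K^*$. Choose $a\in B$ such that $B[1/a]$ is a chart in which $g$ and the elements occurring in $\psi$ are units.

We say that a non-trivial valuation $v$ **rejects** $f$ if $v(f)+\Phi(v)\le0$. For a set $\mathcal W$ of valuations non-negative on $B$, let $\mathcal J(\mathcal W)$ be the $B$-module of those $f\in B[1/a]$ that no element of $\mathcal W$ rejects. Let $\mathcal J$ be this module for the set of all valuations non-negative on $B$.

**Proposition 5.1:** *There is a finite set $\mathcal W$ of divisorial valuations of $B$ with $\mathcal J=\mathcal J(\mathcal W)$. The module $\mathcal J$ is finitely generated.*

*Proof:* We begin with a compactness argument as in [4]. We claim that $f\in B[1/a]$ lies in $\mathcal J_{\mathfrak p}$ if no valuation non-negative on $B_{\mathfrak p}$ rejects it. By Lemma 1.2, a valuation non-negative on $B$ that rejects $f$ has $v(a)>0$, and those with $v(a)=1$ form a compact set. Each of them is positive on some element of $B\setminus\mathfrak p$. So a product $b$ of finitely many such elements has values bounded away from zero on this set, and $b^Mf\in\mathcal J$ for large $M$.

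Next we show that the proposition is equivalent to the following statement, and that it suffices to check the statement when $\mathfrak p$ is minimal over $\mathcal J:f$.

$(*)$ *If $f\notin\mathcal J_{\mathfrak p}$, then a divisorial valuation non-negative on $B_{\mathfrak p}$ rejects $f$.*

The proposition gives $(*)$ by localizing a finite intersection. Conversely, consider finite sets $\mathcal W$ of divisorial valuations that contain the Rees valuations of $aB$. Then $\mathcal J(\mathcal W)\subseteq a^{-M}\overline B$ for some $M$, so it is finitely generated. Choose $\mathcal W$ so that $\mathcal J(\mathcal W)/\mathcal J$ has minimal support. If this support has a minimal prime $\mathfrak p$, enlarge $\mathcal W$ to make the length at $\mathfrak p$ minimal. Apply $(*)$ to some $f\in\mathcal J(\mathcal W)$ outside $\mathcal J_{\mathfrak p}$. Adjoining the resulting valuation lowers the length, a contradiction.

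*Case 1: $B$ is finitely generated over a field $k$.* Let $\mathfrak p$ be minimal over $\mathcal J:f$. After localizing $B$ and enlarging $k$, we may assume that $\mathfrak p$ is maximal and is the radical of $\mathcal J:f$. Some valuation non-negative on $B$ rejects $f$, and all such valuations are centered at $\mathfrak p$. Write $B=k[b_1,\dots,b_s]$ with $b_l\ne0$, and put
$$\theta(v)=\max(0,-v(b_1),\dots,-v(b_s)).$$

Being centered at $\mathfrak p$ is an open condition on valuations of $K$ over $k$. Indeed, it means being positive on finitely many generators of $\mathfrak p$, chosen to include a monic polynomial in each $b_l$.

Define $\|v\|$ as in Section 3, with $f$, $g$ and the $b_l$ among the $x_l$. By Lemma 1.2, every valuation rejecting $f$ has $\|v\|>0$. Those with $\|v\|=1$ that are not centered at $\mathfrak p$ form a compact set, on which $\theta>0$. So for large $M$, the non-trivial solutions of
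$$v(f)+\Phi(v)+M\theta(v)\le0$$
are exactly the valuations centered at $\mathfrak p$ that reject $f$. By Corollary 4.3 one of them is divisorial.

*Case 2: $B=R[b_1,\dots,b_s]$ for a chart $R$.* Let $v$ be non-negative on $B_{\mathfrak p}$ and reject $f$. Localize $R$ at the center $\mathfrak m$ of $v$. Write $\hat R=k[[X_1,\dots,X_d]]$ and $P=k[X_1,\dots,X_d]$.

Generators of the $p^{-1}$-linear maps of $R$ and of $P$ extend to generators for $\hat R$. A valuation of $R$ or $P$ that is centered at the closed point and has finite log discrepancy extends continuously to $\hat R$. Inequality (1) persists, so the elements of infinite value form a $\phi$-stable proper ideal, which is zero. Thus such valuations of $R$, $\hat R$ and $P$ correspond to each other, with equal log discrepancies and residue fields. Divisorial valuations correspond too, since they are those of residual transcendence degree $d-1$, see [14, §9.3].

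Write $f$, $g$, the $b_l$ and the elements occurring in $\psi$ as quotients of non-zero elements $\alpha_i\in R$. Choose $M\ge1$ with $v(\alpha_i)\le Mv(\mathfrak m)$ for all $i$, and choose $\alpha_i'\in P$ congruent to $\alpha_i$ modulo $\mathfrak m^{M+1}\hat R$. Replacing $\alpha_i$ by $\alpha_i'$ defines $f'$, $b_l'$ and $\Phi'$. Then $v$ rejects $f'$ and is non-negative on
$$B'=P[\,b_l',\ X_j^M/\alpha_i'\,].$$
By $(*)$ in Case 1, some divisorial $w$ rejects $f'$ and has center on $B'$ contained in that of $v$.

As $A(w)>0$, some $w(\alpha_i')$ is positive, and hence all $w(X_j)$ are positive. So $w$ gives a divisorial valuation of $R$. Each $\alpha_i/\alpha_i'$ has residue $1$ for both $v$ and $w$. Therefore $w$ rejects $f$, and each element of $B$ differs from an element of $B'$ by a term of positive value for both $v$ and $w$. Hence $w$ is non-negative on $B_{\mathfrak p}$. ∎

**Theorem 5.2:** *Let $R$ be an F-finite regular domain, $I$ a non-zero ideal and $\lambda\ge0$. There are finitely many normalized divisorial valuations $v_1,\dots,v_m$ of $R$ such that for all integers $n\ge0$,*
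$$\operatorname{adj}(I^{\lambda+n})=\bigcap_{i=1}^m\{r\in R\mid v_i(r)+v_i(J_{R_{v_i}/R})+1>(\lambda+n)v_i(I)\}.$$
*Moreover, every $r\in\operatorname{adj}(I^\lambda)$ satisfies $v(r)+A(v)>\lambda v(I)$ for all non-trivial real valuations $v$ non-negative on $R$, with $A$ computed in local charts.*

*Proof:* Cover $\operatorname{Spec}R$ by finitely many charts $R'$, and let $g$ run over a finite set of non-zero generators of $I$. A valuation non-negative on $R$ is non-negative on one of the rings $B=R'[I/g]$, and then $v(I)=v(g)$. Apply Proposition 5.1 to each $B$, with $\psi=0$ and $a=g$, and test the elements $r/g^n\in B[1/a]$. ∎

The case $\lambda=0$ answers the question of Hübl and Swanson for these rings.

**Corollary 5.3:** *Adjoints in $R$ commute with localization. If $I$ is proper and $r\in R$ is non-zero, then the infimum of*
$$\frac{v(r)+v(J_{R_v/R})+1}{v(I)}$$
*over the normalized divisorial valuations with $v(I)>0$ is attained, and so is rational. In particular this holds for the log canonical threshold of $I$, which is the case $r=1$.*

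*Proof:* Finite intersections commute with localization. Let $\lambda$ be the infimum. Rescale a minimizing sequence so that $v(I)=1$. By Lemma 1.2 it has a limit point, which satisfies $v(r)+A(v)\le\lambda v(I)$. By Theorem 5.2, $r\notin\operatorname{adj}(I^\lambda)$. So some divisorial valuation attains $\lambda$. ∎

**Corollary 5.4:** *Let $X$ be a normal variety over a perfect field. There is a proper birational morphism $\pi:Y\to X$, with $Y$ normal, such that $\pi'_*\omega_{Y'}=\pi_*\omega_Y$ for every normal proper birational $\pi':Y'\to X$ dominating $Y$. In particular, the pseudo-rational locus of $X$ is open.*

*Proof:* Fix a non-zero rational top form $\omega$, and define $\phi$ through the Cartier operator by $C(f\omega)=\phi(f)\omega$. Then $A(\operatorname{ord}_E)=1+\operatorname{ord}_E\omega$ for every divisor $E$ over $X$. Apply Proposition 5.1 with $\Phi=A$ to a finite affine cover, and let $Y$ be a model on which all the resulting valuations are divisors. The pseudo-rational locus is the set where $X$ is Cohen–Macaulay and $\pi_*\omega_Y=\omega_X$. ∎

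## 6. Jumping numbers on varieties

We return to the setting of Section 3, with $\Phi=A+\psi$ proper on $\mathcal V$. Let $\lambda$ be a real number.

**Lemma 6.1:** *Let $y\in K$ be transcendental over $k$, and suppose that $\Phi(v)\ge\lambda$ for all $v\in\mathcal V$ trivial on $k(y)$. Then for each monic irreducible $g\in k[y]$ there is $M_g\ge0$ such that*
$$\Phi(v)\ge\lambda-M_gv(g)\quad\text{for all divisorial }v\in\mathcal V\text{ with }v(g)>0,$$
*and $M_g=0$ for all but finitely many $g$.*

*Proof:* If $t$ is algebraic over $k(y)$, the elements of $\mathcal V$ have only finitely many restrictions to $k(t,y)$, and it suffices that $\Phi$ is bounded below. Otherwise take $y_1=y$, and let $z^*$ be the $t$-adic valuation of $k(y)(t)$. Then $\Phi_1(z^*)\ge\lambda$. The open sets $U_g=\{z'\mid z'(g)>0\}$ are disjoint. MacLane's construction reaches each divisorial point of $U_g$ from $z^*$ along edges inside $U_g$. For linear $g$, the first of these is the part $s>0$ of an edge.

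Suppose that $z'\in U_g$ is divisorial with $\Phi_1(z')<\lambda$. The descent in Step 4 of Section 4 then stops before it reaches $z^*$, so $U_g$ contains a special point with $\Phi_1<\lambda$. By discreteness, $\Phi_1\le\lambda-\delta$ there, with $\delta>0$ independent of $g$. Points in infinitely many distinct $U_g$ accumulate only at $z^*$. By compactness of $\{\Phi_1\le\lambda-\delta\}$, only finitely many $g$ occur.

Fix one of them, and let $z'\in U_g$ be divisorial with $s=z'(g)<1/m_0$. Let $z_s$ be the point with parameter $s$ on the edge with key polynomial $g$. Since $s$ has denominator greater than $m_0$, all further augmentations leading from $z_s$ to $z'$ have degree greater than $m_0$. By Proposition 4.2(ii) and semicontinuity,
$$\Phi_1(z')\ge\Phi_1(z_s)\ge\lambda-Cs,$$
with $C$ depending only on $g$. For $s\ge1/m_0$ use that $\Phi$ is bounded below. ∎

Let $B=k[b_1,\dots,b_s]$ have field of fractions $K$, with $\theta$ as in Section 5. Call $v\in\mathcal V$ **bad** if it is divisorial, non-negative on $B$, and $\Phi(v)<\lambda$.

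**Lemma 6.2:** *If there are no bad valuations, then $\Phi+M\theta\ge\lambda$ on $\mathcal V$ for some $M$. In general, the set of primes of $B$ that contain the center of a bad valuation is closed.*

*Proof:* We prove the first claim by induction on the transcendence degree. Let $b_l$ be transcendental over $k$. By induction over $k(b_l)$, the inequality holds for some $M$ on the valuations in $\mathcal V$ trivial on $k(b_l)$. Apply Lemma 6.1 to $\Phi+M\theta$, with $y=g=1/b_l$. After enlarging $M$, the inequality holds for all divisorial $v$ with $v(b_l)<0$. Doing this for every $l$ gives it for all divisorial $v\in\mathcal V$, and Theorem 4.1 gives it on $\mathcal V$.

Next, let $y_1,\dots,y_j\in B$ be algebraically independent, and suppose that no bad valuation is trivial on $k(y_1,\dots,y_j)$. We claim that some non-zero $g\in k[y_1,\dots,y_j]$ lies in the centers of all bad valuations. For $j=1$, apply the first claim over $k(y_1)$ and then Lemma 6.1. For $j>1$, apply this case over $k(y_1,\dots,y_{j-1})$, clear denominators, invert the resulting polynomial in $B$, and use induction on $j$.

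Finally, let $\mathfrak p$ be a generic point of the closure of the set of centers of bad valuations. After inverting an element, this closure is $V(\mathfrak p)$. Let $y_1,\dots,y_j\in B$ lift a transcendence basis of $B/\mathfrak p$. No non-zero polynomial in them lies in $\mathfrak p$, so some bad valuation is trivial on $k(y_1,\dots,y_j)$. Its center is $\mathfrak p$. ∎

Let $X$ be a normal variety over an F-finite field, $\Delta\ge0$ a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier, and $I$ a non-zero ideal sheaf. A section of the multiplier ideal $\mathcal J(X,\Delta,I^\lambda)$ over an open set $U$ is a function $f$ with $v(f)+A_{X,\Delta}(v)>\lambda v(I)$ for all divisorial $v$ centered on $U$, where $A_{X,\Delta}$ is the usual log discrepancy.

**Theorem 6.3:** *There is a proper birational morphism $\pi:Y\to X$, with $Y$ normal and $I\mathcal O_Y=\mathcal O_Y(-D)$ invertible, such that for all real $\lambda\ge0$,*
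$$\mathcal J(X,\Delta,I^\lambda)=\pi_*\mathcal O_Y\big(\lceil K_Y-\pi^*(K_X+\Delta)-\lambda D\rceil\big).$$
*In particular, these ideals are coherent, and their jumping numbers form a discrete set of rational numbers.*

*Proof:* Cover the blow-up of $I$ by finitely many affine sets $\operatorname{Spec}B$ on which $I=(t)$ and $A_{X,\Delta}=A+\psi$, with $\psi(v)$ a rational multiple of some $v(h)$. Let $\mathcal J_\lambda$ be the module of Section 5 for $A+\psi-\lambda v(t)$. Then $\mathcal J_{\lambda+1}=t\mathcal J_\lambda$. We show that $\mathcal J_\lambda$ takes only finitely many values for $0\le\lambda\le1$. We may assume that $t$ is not a unit.

Let $0\ne f\in\mathcal J_0$, and include $f$ and the $b_l$ among the $x_l$. On the set $\|v\|=1$, the function $A+\psi+v(f)$ has compact sublevel sets, and it is positive where $\theta=0$. So for large $M$ and some $\delta>0$,
$$\Phi_f=A+\psi+v(f)+M\theta\ge\delta\|v\|.$$
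Thus $\Phi_f$ is proper on $\mathcal V$. For $\lambda\ge0$, we have $f\in(\mathcal J_\lambda)_{\mathfrak p}$ exactly when $\Phi_f>\lambda$ on the valuations in $\mathcal V$ non-negative on $B_{\mathfrak p}$, and likewise for $B$ itself. Applying properness to generators of $\mathcal J_\lambda$ gives $\mathcal J_{\lambda+\epsilon}=\mathcal J_\lambda$ for small $\epsilon>0$.

For $\lambda>0$ put $\mathcal J^-=\bigcap_{\epsilon>0}\mathcal J_{\lambda-\epsilon}$. Suppose that $f\in\mathcal J_0$ lies in every $(\mathcal J_{\lambda-\epsilon})_{\mathfrak p}$. By the second part of Lemma 6.2, there is $b\notin\mathfrak p$ such that $\Phi_f$ has no bad valuations on $B[1/b]$. By the first part, $b^{M'}f\in\mathcal J^-$ for some $M'$. Hence
$$(\mathcal J^-)_{\mathfrak p}=\bigcap_{\epsilon>0}(\mathcal J_{\lambda-\epsilon})_{\mathfrak p}.$$
The supports of the modules $\mathcal J_{\lambda-\epsilon}/\mathcal J^-$ stabilize as $\epsilon\to0$. At a minimal prime of the stable support we would have a descending chain of non-zero modules of finite length with zero intersection. So $\mathcal J_{\lambda-\epsilon}=\mathcal J^-$ for small $\epsilon>0$.

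Therefore $[0,1)$ is a finite union of intervals $[\lambda_i,\lambda_{i+1})$ on which $\mathcal J_\lambda$ is constant. A finite set of valuations that determines $\mathcal J_{\lambda_i}$, as in Proposition 5.1, determines $\mathcal J_\lambda$ on that interval and on its integer translates. Let $Y$ be a normal model over the blow-up on which all these valuations are divisors. ∎

**Remark:** The klt locus of $(X,\Delta)$ is open by Theorem 6.3. The log canonical locus is open as well. On an affine open set $\operatorname{Spec}B$ of $X$, take $t=a$ as in Section 5 and choose $n$ with $f=a^n\in\mathcal J_0$. Lemma 6.2, applied to $\Phi_f$ and $\lambda=n$, shows that the complement is closed.
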